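\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{mr}{Main Result}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\diag}{\mathrm{diag}}

\title[Infinitely many maximal Hamiltonian tori]{Infinitely many maximal Hamiltonian tori on compact symplectic manifolds of dimension at least six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Hamiltonian group of a compact symplectic four-manifold has finitely many conjugacy classes of maximal tori, and a compact symplectic manifold of any dimension has finitely many toric structures. We prove that finiteness of maximal tori fails in every even dimension greater than four. It fails for suitable product forms on $\C P^3\times S^2$ and on $(S^2)^d$, $d\geq 4$. These manifolds also carry infinitely many non-conjugate Hamiltonian diffeomorphisms of one finite order, none of which is holomorphic for any K\"ahler structure. In dimension six, we attach to every pure mapping class of a marked sphere a maximal torus on a fixed blow-up of $(S^2)^3$. The torus determines the mapping class up to conjugacy and inversion.
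\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

This paper is about the number of Hamiltonian torus actions that a single compact symplectic manifold $(M,\omega)$ can carry. A {\bf torus} in the group $\Ham(M,\omega)$ of Hamiltonian diffeomorphisms is the image of an effective Hamiltonian torus action. It is {\bf maximal} if no larger torus contains it. Since tori have dimension at most $\frac12\dim M$, every torus lies in a maximal one.

In dimension four, Hamiltonian actions are governed by combinatorics. Toric actions are classified by polygons \cite{delzant} and circle actions by labeled graphs \cite{karshon}, and all of them preserve a K\"ahler structure. Godinho, Mwakyoma-Oliveira and Sepe \cite{gms} extended the results on circle actions to orbifolds with isolated cyclic singular points. Such theorems list pairs consisting of a space and an action. To understand the symmetries of a given space, one must also know how often it occurs in the list.

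For manifolds, the known answers are finite. Karshon counted the maximal tori of Hirzebruch surfaces \cite{karshon_tori}. Karshon, Kessler and Pinsonnault showed that a compact symplectic four-manifold has finitely many toric actions \cite{kkp}, and McDuff, using an idea of Borisov, proved this in every dimension \cite{mcduff}. Pinsonnault proved that, in dimension four, there are finitely many maximal tori of any rank up to conjugation by symplectomorphisms \cite{pinsonnault}. In these cases $\Ham(M,\omega)$ resembles a Lie group, whose maximal tori are all conjugate, up to a finite ambiguity. The next question is whether this holds for all compact symplectic manifolds:
\begin{center}
{\em does $\Ham(M,\omega)$ always have finitely many conjugacy classes of maximal tori?}
\end{center}

We show that it does not. Our first main result says that finiteness fails for products of very standard manifolds (see Section \ref{sec:proof1}). We write $\sigma$ for the round area form on $S^2$ of total area one.

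\begin{mr}\label{mr1}
Let $(B,\omega_B)$ be a compact symplectic toric manifold of dimension six. There exist $\varepsilon_0>0$ and an integer $n$ with the following property. Let $0<\varepsilon<\varepsilon_0$, let $(N,\omega_N)$ be any compact symplectic manifold, possibly a point, and set
$$(M,\omega)=(B\times S^2\times N,\ \omega_B\oplus\varepsilon\sigma\oplus\omega_N).$$
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item The group $\Ham(M,\omega)$ has infinitely many maximal tori, no two of which are conjugate by a homeomorphism of $M$.
\item The group $\Ham(M,\omega)$ has infinitely many elements of order $n$, no two of which are conjugate by a homeomorphism. None of these elements preserves a complex structure on $M$ that admits a K\"ahler metric.
\item If $N$ is a point, then $(M,\omega)$ carries infinitely many Hamiltonian circle actions with isolated fixed points, no two of which are conjugate by a homeomorphism. They all have the same weights and the same moment map values at the fixed points.
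\end{enumerate}
\end{mr}

For instance, $M$ may be $\C P^3\times S^2$, or $(S^2)^d$ with $d\geq4$. By part (3), the data at the fixed points do not determine a circle action up to finitely many possibilities, even if the symplectic manifold is given and is toric.

Our second main result treats the remaining dimension (see Section \ref{sec:proof2}). Let $\PMod_r$ be the pure mapping class group of a sphere with $r$ marked points. Let $\mathrm{Mod}^{\pm}_r$ be the extended mapping class group, whose elements may permute the marked points and reverse the orientation.

\begin{mr}\label{mr2}
For every $r\geq4$ there is a compact, simply connected symplectic six-manifold $M_r$, obtained from $S^2\times S^2\times S^2$ by blowing up spheres, with a two dimensional maximal torus $T_\beta\subset\Ham(M_r)$ for every $\beta\in\PMod_r$. If $T_\beta$ and $T_{\beta'}$ are conjugate by a symplectomorphism, then $\beta'$ is conjugate to $\beta$ or to $\beta^{-1}$ in $\mathrm{Mod}^{\pm}_r$.
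\end{mr}

Together with \cite{pinsonnault}, these results determine the dimensions in which finiteness holds.

\begin{cor}
There is a compact, simply connected symplectic manifold of dimension $2d$ with infinitely many maximal tori, pairwise non-conjugate by symplectomorphisms, if and only if $d\geq3$.
\end{cor}

The closest earlier work is the classification of tall complexity one spaces by Karshon and Tolman \cite{kt2,kt3}. They introduced an invariant called the {\bf painting} and used it to produce infinitely many non-isomorphic Hamiltonian $T$-manifolds with the same local data \cite[Section 1]{kt3}. Our invariants are versions of theirs: a degree of a map to $S^2$ in Main Result \ref{mr1}, and a monodromy in Main Result \ref{mr2}. Hamiltonian actions with isolated fixed points and no invariant K\"ahler structure were first found by Tolman \cite{tolman}. Charton, Kessler and Tolman showed that a non-trivial painting obstructs such a structure \cite{ckt}. What we add is that infinitely many of these actions exist for {\em one and the same symplectic form}. To the best of our knowledge, no compact symplectic manifold with infinitely many conjugacy classes of maximal tori was known before.

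The difficulty is uniformity. A weak coupling argument puts any one of the actions of Main Result \ref{mr1} on the standard product, but with a bound on $\varepsilon$ that depends on the action. We avoid this by constructing one symplectomorphism $G$ of a sublevel set of a component of the moment map, which is equivariant near the boundary but not inside. Conjugating the action by $G^k$ on the sublevel set gives a new action for every $k$ and does not change the symplectic form.

For Main Result \ref{mr1}, $G$ comes from a gauge transformation by weak coupling (cf. \cite{gls,kedra_mcduff}). For Main Result \ref{mr2}, it comes from moving blown-up balls around each other, as in \cite{wu}. We show that this motion is trivial once the symmetry is forgotten by an argument close to Seidel's treatment of squared Dehn twists \cite{seidel}.

\subsection*{Structure of the paper}
Section \ref{sec:twist} defines twisted actions. In Section \ref{sec:products} we construct a twist on a product, introduce an invariant of diffeomorphisms of finite order and prove Main Result \ref{mr1}. In Section \ref{sec:six} we construct the manifolds $M_r$ and prove Main Result \ref{mr2} and the Corollary. Section \ref{sec:final} discusses equivariant cohomology and the limits of the method.

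\subsection*{Conventions}
Symplectic manifolds are connected and have no boundary. A torus $T$ has Lie algebra $\mathfrak t$ and integral lattice $\ell=\ker\exp$. We identify $\ell^*$ with the group of characters of $T$. The Hamiltonian vector field of $F$ satisfies $\iota_{X_F}\omega=-dF$, so that $\pi|z|^2$ generates the standard action of $S^1=\R/\Z$ on $\C$. Cohomology has integer coefficients unless stated otherwise.

\section{Twisting a Hamiltonian action}\label{sec:twist}

Let $T$ act effectively on a compact symplectic manifold $(M,\omega)$ with moment map $\Phi$. Fix $\xi\in\ell$, set $H=\langle\Phi,\xi\rangle$ and choose values $c_1<c_2$ of $H$. We write
$$W=\{H<c_2\},\qquad C=\{c_1<H<c_2\}.$$

\begin{definition}\label{def:twist}
A {\bf twist} is a diffeomorphism $G:W\to W$ that satisfies $H\circ G=H$ and commutes with the $T$-action on $C$. The {\bf twisted action} $\rho_G$ of $T$ on $M$ is
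$$\rho_G(t)(x)=\begin{cases}G^{-1}(t\cdot G(x))&\text{if }H(x)<c_2,\\ t\cdot x&\text{if }H(x)>c_1.\end{cases}$$
\end{definition}

The two formulas agree on $C$, so $\rho_G$ is a smooth, effective action. Twists form a group.

\begin{lemma}\label{lem:twist}
\mbox{}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item If a twist $G$ preserves $\omega$, then $\rho_G$ is a Hamiltonian action on $(M,\omega)$. Its moment map $\Phi_G$ equals $\Phi\circ G$ on $W$ and $\Phi$ on $\{H>c_1\}$.
\item If $G_s$, $s\in[0,1]$, is a smooth path of twists, then $\rho_{G_0}$ and $\rho_{G_1}$ are conjugate by a diffeomorphism of $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $\Phi\circ G$ is a moment map for $\rho_G$ on $W$, so it suffices to show that $\Phi\circ G=\Phi$ on $C$. There both are moment maps for the same action, hence their difference is locally constant. A level set $L\subset C$ of $H$ is compact and connected \cite{atiyah}, and $G(L)=L$. The value $v$ of the difference on $L$ therefore satisfies $\Phi(L)+v=\Phi(L)$, which forces $v=0$.

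Part (2) is the theorem of Palais and Stewart \cite{ps}: the members of a smooth one-parameter family of actions of a compact Lie group on a compact manifold are conjugate by diffeomorphisms.
\end{proof}

\begin{remark}\label{rmk:local}
Suppose that $G$ preserves $\omega$. On each of the invariant open sets $W$ and $\{H>c_1\}$, the pair $(\rho_G,\Phi_G)$ is isomorphic to the original one, through $G$ and the identity respectively. In particular, the two actions have the same stabilizers over each value of the moment map, and the same weights and moment map values at the fixed points. For $c_1<c<c_2$, the twisted $T$-manifold is obtained by gluing the original pieces $\{H\leq c\}$ and $\{H\geq c\}$ along the restriction of $G$ to $\{H=c\}$.
\end{remark}

\section{Exotic actions on products}\label{sec:products}

\subsection{An equivariant gauge transformation}\label{sec:gauge}

Let $T$ be the three dimensional torus acting on $B$, with moment map $\Phi_B$ and moment polytope $\Delta$. Let $\nu_1,\dots,\nu_l\in\ell$ be the primitive inward normals to the facets of $\Delta$, let $D_1,\dots,D_l\subset B$ be the preimages of the facets, and set
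$$Z=D_1\cup\dots\cup D_l=\Phi_B^{-1}(\partial\Delta).$$
We may assume that $0$ is a vertex of $\Delta$ and that $\nu_1,\nu_2,\nu_3$ are the normals at this vertex. They form a basis of $\ell$. A neighborhood of the corresponding fixed point is then identified with a neighborhood of $0\in\C^3$, with the standard action and with $Z=\{z_1z_2z_3=0\}$.

Choose $\xi=\xi_1\nu_1+\xi_2\nu_2+\xi_3\nu_3$ with positive integers $\xi_i$, not parallel to any $\nu_j$. Then we can choose $\chi\in\ell^*$ such that
\begin{equation}\label{eq:chi}
\langle\chi,\xi\rangle=0\qquad\text{and}\qquad\chi_j:=\langle\chi,\nu_j\rangle\neq0\quad\text{for all }j.
\end{equation}
Let $K=\exp(\R\xi)$ and $H=\langle\Phi_B,\xi\rangle$. For small $c_2>0$, the set $E=\{H\leq c_2\}$ is the ellipsoid $\{\pi\sum\xi_i|z_i|^2\leq c_2\}$ in the chart above. We fix such a $c_2$ and some $c_1\in(0,c_2)$.

Set $\Lambda(t)=\diag(\chi(t),1)\in\mathrm U(2)$ and, with $\zeta=e^{2\pi i/3}$,
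$$a(z)=|z_1|^2+\zeta|z_2|^2+\zeta^2|z_3|^2.$$
The function $a$ vanishes exactly where $|z_1|=|z_2|=|z_3|$. Thus $f=a/|a|$ is defined on $(Z\cap E)\smallsetminus\{0\}$.

\begin{lemma}\label{lem:gauge}
There exist an integer $m\geq1$ and a smooth $K$-invariant map $\gamma:E\to\SU(2)$ such that, wherever $H(z)\geq c_1$,
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\gamma(t\cdot z)=\Lambda(t)\gamma(z)\Lambda(t)^{-1}$ for all $t\in T$, and
\item $\gamma(z)=\diag(f(z)^m,f(z)^{-m})$ if $z\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b=b_1b_2b_3$, where $b_i=z_i^{\chi_i}$ if $\chi_i>0$ and $b_i=\bar z_i^{\,-\chi_i}$ if $\chi_i<0$. Then $b(t\cdot z)=\chi(t)b(z)$, and $b$ vanishes exactly on $Z$. The only common zero of $a$ and $b$ is the origin, so
$$\gamma_0=\frac{1}{\sqrt{|a|^2+|b|^2}}\begin{pmatrix}a&b\\-\bar b&\bar a\end{pmatrix}$$
is a smooth map $E\smallsetminus\{0\}\to\SU(2)$. Every pointwise power $\gamma_0^m$ satisfies (a) and (b), and is $K$-invariant by \eqref{eq:chi}.

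Fix $c_0\in(0,c_1)$. The quotient $P=\{H=c_0\}/K$ is a weighted projective plane. It is a finite complex of dimension four and $H^3(P)$ is finite. Let $w$ generate $H^3(\SU(2))$. Since $(\gamma_0^j)^*w=j\,\gamma_0^*w$, some power $\gamma_0^j:P\to\SU(2)$ with $j\geq1$ pulls $w$ back to zero. By Hopf's theorem, it is homotopic to a map that sends the three-skeleton of $P$ to the identity. As $\pi_4(S^3)=\Z/2$, its square is null-homotopic. Set $m=2j$.

The space $\{H\leq c_0\}/K$ is the cone on $P$. Hence $\gamma_0^m$ extends from $E\cap\{H\geq c_0\}$ to a continuous $K$-invariant map $E\to\SU(2)=S^3\subset\R^4$. Approximate it by a smooth map to $\R^4$ that is unchanged on $\{H\geq c_1\}$, average over $K$ and project radially to $S^3$. The result is $\gamma$.
\end{proof}

\subsection{A symplectic twist}

We identify $S^2$ with $\C P^1$ and let $T$ act on $B\times S^2$ by
$$t\cdot(z,x)=(t\cdot z,\Lambda(t)x).$$
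This action is effective and Hamiltonian for $\omega_\varepsilon=\omega_B\oplus\varepsilon\sigma$. The circle $K$ acts trivially on $S^2$, so we may take the $\xi$-component of the moment map to be the pullback of $H$. By Lemma \ref{lem:gauge}(a), the map
$$\widehat\gamma(z,x)=(z,\gamma(z)x)$$
is a twist of $W=\{H<c_2\}\subset B\times S^2$.

\begin{proposition}\label{prop:moser}
There exists $\varepsilon_0>0$ such that, for $0<\varepsilon<\varepsilon_0$, the twist $\widehat\gamma$ is joined by a smooth path of twists to a twist $G$ that preserves $\omega_\varepsilon$.
\end{proposition}

\begin{proof}
Let $\mu:S^2\to\mathfrak u(2)^*$ be an equivariant moment map for $\sigma$. The pullback of $\sigma$ by the action map $\mathrm U(2)\times S^2\to S^2$ is $\sigma+d\langle\mu,g^{-1}dg\rangle$. Hence, on $E\times S^2$,
$$\widehat\gamma^*\omega_\varepsilon=\omega_\varepsilon+\varepsilon\,d\lambda,\qquad\text{where }\lambda=\langle\mu,\gamma^{-1}d\gamma\rangle.$$
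The form $\lambda$ vanishes on the fibers $\{z\}\times S^2$. Since $\gamma$ is $K$-invariant, so is $\lambda$, and $\lambda(X_H)=0$. By Lemma \ref{lem:gauge}(a) and the equivariance of $\mu$, the form $\lambda$ is $T$-invariant on $C$.

For $s\in[0,1]$, set $\Omega_s=\omega_\varepsilon+s\varepsilon\,d\lambda$. As $d\lambda$ vanishes on the fibers, $\omega_B^3\wedge d\lambda=0$, and so
$$\Omega_s^4=4\varepsilon\,\omega_B^3\wedge\sigma+O(\varepsilon^2)$$
uniformly on the compact set $[0,1]\times E\times S^2$. Thus there is $\varepsilon_0>0$ such that all the $\Omega_s$ are symplectic for $0<\varepsilon<\varepsilon_0$.

Define a vector field $V_s$ by $\iota_{V_s}\Omega_s=-\varepsilon\lambda$. Cartan's formula gives $\iota_{X_H}d\lambda=0$, so $\iota_{X_H}\Omega_s=-dH$. Therefore
$$dH(V_s)=\Omega_s(V_s,X_H)=-\varepsilon\lambda(X_H)=0.$$
The level sets of $H$ are compact, so the flow $\psi_s$ of $V_s$ exists on $W$ for all $s\in[0,1]$. It preserves $H$ and commutes with $T$ on $C$, i.e., it is a twist. By Moser's argument, $\psi_s^*\Omega_s=\omega_\varepsilon$. The path $\widehat\gamma\circ\psi_s$ starts at $\widehat\gamma$ and ends at a twist $G$ with $G^*\omega_\varepsilon=\psi_1^*\Omega_1=\omega_\varepsilon$.
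\end{proof}

We now fix $\varepsilon<\varepsilon_0$ and, for each integer $k\geq1$, we set
$$\rho_k=\rho_{G^k},\qquad\rho'_k=\rho_{\widehat\gamma^k}.$$
We let both act on $M=B\times S^2\times N$, trivially on $N$. By Lemma \ref{lem:twist}, {\em every} $\rho_k$ is a Hamiltonian action on $(M,\omega)$. Taking $k$-th powers of the path in Proposition \ref{prop:moser}, we also see that $\rho_k$ is conjugate to $\rho'_k$ by a diffeomorphism.

\subsection{An invariant of elements of finite order}

The action $\rho'_k$ covers the action on $B$. Over a point of $Z$, the stabilizer rotates the sphere about an axis, which we now record. Define $v_k:Z\to S^2$ by
$$v_k(z)=\begin{cases}\gamma(z)^{-k}[1:0]&\text{if }H(z)<c_2,\\ {[1:0]}&\text{if }H(z)>c_1.\end{cases}$$
The formulas agree on the overlap by Lemma \ref{lem:gauge}(b). Let $u\in H^2(S^2)$ be the first Chern class of the tautological line bundle.

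In Delzant's construction of $B$, the points with non-negative real homogeneous coordinates form a manifold with corners that $\Phi_B$ maps homeomorphically onto $\Delta$. Its boundary $S\subset Z$ is a two-sphere. It is a union of smooth polygons $S_j\subset D_j$, whose edges lie in the intersections $D_i\cap D_j$.

\begin{lemma}\label{lem:degree}
Let $s=v_1^*u\in H^2(Z)$. Then $v_k^*u=ks$, the class $s$ vanishes on each $D_j$, and $\langle s,[S]\rangle=\pm m$. In particular, $s$ has infinite order.
\end{lemma}

\begin{proof}
Fix $c\in(c_1,c_2)$ and let $e_1=(1,0)\in\C^2$. The pullback of the tautological bundle by $v_k$ is trivialized by $\gamma^{-k}e_1$ over $Z\cap\{H\leq c\}$ and by $e_1$ over $Z\cap\{H\geq c\}$. By Lemma \ref{lem:gauge}(b), the clutching function is $f^{-mk}$. Hence $v_k^*u=ks$.

The set $D_j\cap\{H=c\}$ is either empty or a three-sphere, so the clutching function is null-homotopic on it and $s|_{D_j}=0$.

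The circle $S\cap\{H=c\}$ divides $S$ into two discs. It projects onto the boundary of the triangle $\Delta\cap\{\langle\cdot,\xi\rangle=c\}$. The function $a$ is linear in the moment map and sends the vertices of this triangle to positive multiples of $1$, $\zeta$ and $\zeta^2$. Thus $f$ has degree $\pm1$ on the circle, and $\langle s,[S]\rangle=\pm m$.
\end{proof}

Only finitely many subgroups of $T$ occur as stabilizers in $B$. Hence we can choose distinct primes $q_1,\dots,q_l$ such that $q_j$ does not divide $\chi_j$, and such that $t_j=\exp(\nu_j/q_j)$ has the same fixed points in $B$ as the circle $\exp(\R\nu_j)$. We set
$$n=q_1\cdots q_l,\qquad\tau=t_1\cdots t_l,\qquad g_k=\rho_k(\tau),\qquad g'_k=\rho'_k(\tau).$$
The element $\tau$ has order $n$, and $\tau^{n/q_j}$ generates the same group as $t_j$. Thus $g_k$ is a Hamiltonian diffeomorphism of order $n$, smoothly conjugate to $g'_k$.

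\begin{definition}
Let $g$ be a diffeomorphism of $M$ of order $n$. We denote by $Z(g)$ the union of the components of codimension four of the fixed point sets of $g^{n/q_1},\dots,g^{n/q_l}$, and we set
$$A(g)=\operatorname{coker}\big(H^2(M)\to H^2(Z(g))\big).$$
\end{definition}

The isomorphism type of $A(g)$ depends only on the group generated by $g$, and it does not change if this group is conjugated by a homeomorphism.

\begin{proposition}\label{prop:order}
The group $A(g_k)$ is finitely generated and contains an element of order exactly $k$.
\end{proposition}

\begin{proof}
We may work with $g'_k$. Let $z\in B$ be fixed by $t_j$; then $z\in Z$. If $H(z)<c_2$, the map $\rho'_k(t_j)$ acts on the sphere over $z$ by $\gamma(z)^{-k}\Lambda(t_j)\gamma(z)^k$. Otherwise it acts by $\Lambda(t_j)$. Since $\chi(t_j)\neq1$, the fixed points on this sphere are $v_k(z)$ and its antipode $-v_k(z)$.

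The components of the fixed point set of $t_j$ in $B$ are preimages of faces of $\Delta$, and $D_j$ is one of them. Those of dimension four are among the $D_i$. Consequently,
$$Z(g'_k)=Z^+\sqcup Z^-,\qquad Z^\pm=\{(z,\pm v_k(z)):z\in Z\}\times N.$$
We identify $Z^\pm$ with $Z\times N$, so that $H^2(Z(g'_k))=H^2(Z\times N)^{\oplus2}$. This group is finitely generated. We claim that the class of $(s,-s)$ has order $k$ in $A(g'_k)$.

The antipodal map has degree $-1$. By Lemma \ref{lem:degree}, the class $u\in H^2(M)$ therefore restricts to $k(s,-s)$. Conversely, suppose that $i(s,-s)$ is the restriction of a class on $M$. On a slice $B\times S^2\times\{\mathrm{pt}\}$ this class has the form $\alpha+ju$, with $\alpha\in H^2(B)$ and $j\in\Z$. Then
$$is=\alpha|_Z+jks\qquad\text{and}\qquad-is=\alpha|_Z-jks$$
in $H^2(Z)$. Subtracting gives $2(i-jk)s=0$. Since $s$ has infinite order, $i=jk$.
\end{proof}

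\subsection{K\"ahler structures}

The next proof is a special case of a principle from mixed Hodge theory: a cohomology class of the ambient manifold that vanishes on a resolution of a subvariety vanishes on the subvariety \cite[8.2.7]{deligne}. We give a direct argument.

\begin{proposition}\label{prop:kahler}
For $k\geq1$, the diffeomorphism $g_k$ preserves no complex structure on $M$ that admits a K\"ahler metric.
\end{proposition}

\begin{proof}
Suppose otherwise. Then $g'_k$ also preserves such a complex structure. Let $\widetilde D_j\subset Z^+$ be the part that lies over $D_j$. The sets $\widetilde D_j$ and $\widetilde D_i\cap\widetilde D_j$ are unions of components of fixed point sets of finite groups of biholomorphisms. Hence they are compact K\"ahler submanifolds.

Represent $u\in H^2(M;\R)$ by $\eta=\eta'+\eta''+\overline{\eta'}$, where $\eta'$ is a closed holomorphic two-form and $\eta''$ is a closed real $(1,1)$-form. By Lemma \ref{lem:degree}, $u$ vanishes on $\widetilde D_j$. The Hodge decomposition and the $dd^c$-lemma on $\widetilde D_j$ then give
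$$\eta'|_{\widetilde D_j}=0\qquad\text{and}\qquad\eta''|_{\widetilde D_j}=dd^ch_j$$
for some real function $h_j$. On $\widetilde D_i\cap\widetilde D_j$ the difference $h_i-h_j$ is pluriharmonic, hence locally constant. So $d^ch_i$ and $d^ch_j$ restrict to the same form there.

Let $\widetilde S$ and $\widetilde S_j$ be the graphs of $v_k$ over $S$ and $S_j$ in a slice $B\times S^2\times\{\mathrm{pt}\}$. Every edge occurs in two polygons with opposite orientations, so Stokes' theorem yields
$$\int_{\widetilde S}\eta=\sum_j\int_{\partial\widetilde S_j}d^ch_j=0.$$
By Lemma \ref{lem:degree}, the left hand side equals $\pm mk$. This is a contradiction.
\end{proof}

\subsection{Proof of Main Result \ref{mr1}}\label{sec:proof1}

The numbers $\varepsilon_0$ and $n$ chosen above depend only on $B$. By Proposition \ref{prop:order}, the torsion subgroup of $A(g_k)$ is finite of order at least $k$. Hence there is an infinite set $\mathcal K$ of positive integers such that the groups $A(g_k)$, $k\in\mathcal K$, are pairwise non-isomorphic. The corresponding $g_k$ are pairwise non-conjugate by homeomorphisms. Together with Proposition \ref{prop:kahler}, this proves part (2).

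For part (1), choose a maximal torus $T_k$ containing $\rho_k(T)$. A homeomorphism that conjugates $T_k$ to $T_{k'}$ conjugates $g_k$ to one of the finitely many elements of order $n$ in $T_{k'}$. Therefore each conjugacy class contains $T_k$ for only finitely many $k\in\mathcal K$, and there are infinitely many classes.

For part (3), let $N$ be a point. The $T$-action on $B\times S^2$ has isolated fixed points, because $\chi\neq0$. By Remark \ref{rmk:local}, every $\rho_k$ has the same weights and moment map values at its fixed points as the untwisted action. Write $\tau=\exp(\theta/n)$ with $\theta\in\ell$. The coset $\theta+n\ell$ does not lie in a finite union of hyperplanes, so it contains a vector $\theta'$ on which none of these weights vanishes. The circle $K'=\exp(\R\theta')$ contains $\tau$.

Every component of the fixed point set of $\rho_k(K')$ is a compact Hamiltonian $T$-manifold and so contains a point fixed by $\rho_k(T)$. By the choice of $\theta'$, the component is just that point. Thus the circle actions $\rho_k|_{K'}$ have isolated fixed points, with weights and moment map values independent of $k$. The unique subgroup of order $n$ of $\rho_k(K')$ is generated by $g_k$. Hence these circles are pairwise non-conjugate by homeomorphisms for $k\in\mathcal K$. \qed

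\section{Mapping classes and maximal tori in dimension six}\label{sec:six}

\subsection{The manifolds \texorpdfstring{$M_r$}{Mr}}\label{sec:Mr}

Let $\Sigma$ be a sphere of area one with marked points $y_1,\dots,y_r$. Let $Q$ be a sphere of area two with its standard circle action. In this section $T=S^1\times S^1$ acts on the first two factors of $Q\times Q\times\Sigma$, with moment map $\Phi=(p_1,p_2)$ onto the square $[0,2]^2$.

Choose disjoint Darboux discs $U_j\cong\{y\in\C:\pi|y|^2<\delta\}$ centered at the marked points, and write $e=\pi|y|^2$. The open set $Q\times Q\times U_j$ is toric, with moment map $(p_1,p_2,e)$. Let $\varepsilon>0$ satisfy $2\varepsilon<\min\{\delta,\frac12\}$; we shrink $\varepsilon$ once more in Section \ref{sec:dehn}. For each $j$, we perform the four symplectic cuts \cite{lerman}
\begin{equation}\label{eq:cuts}
\begin{aligned}
p_1+e&\geq2\varepsilon,&\qquad(2-p_1)+e&\geq2\varepsilon,\\
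p_2+e&\geq\varepsilon,&\qquad(2-p_2)+e&\geq\varepsilon.
\end{aligned}
\end{equation}
The first two are toric blow-ups along two disjoint spheres in $Q\times Q\times\{y_j\}$. The last two are toric blow-ups along the proper transforms of the other two invariant spheres there. They are admissible because the edges of the moment image adjacent to these proper transforms have lattice length at least $2\varepsilon$.

We call the result $M_r$. It is a compact, simply connected Hamiltonian $T$-manifold, and we still denote its moment map by $\Phi=(p_1,p_2)$. Let $X$ be the blow-up of $Q\times\Sigma$ at $2r$ points given by the last two cuts in \eqref{eq:cuts}. It is simply connected and carries a circle action with moment map $p_2$. Finally, let
$$R=[2\varepsilon,2-2\varepsilon]\times[\varepsilon,2-\varepsilon].$$

\begin{lemma}\label{lem:Mr}
\mbox{}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
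\item The slab $\{\frac12<p_1<\frac32\}\subset M_r$ is isomorphic, as a Hamiltonian $T$-manifold, to the product of the cylinder $(\frac12,\frac32)\times S^1$ and $X$.
\item The quotient $\Phi^{-1}(R)/T$ is naturally identified with $R\times\Sigma$. The non-free orbits in it are the points of $\partial R\times\{y_1,\dots,y_r\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two cuts do not meet the slab and the last two do not involve the first factor. This proves (1).

Over $R$, the inequalities \eqref{eq:cuts} hold for all $e\geq0$ and are strict for $e>0$. So nothing changes away from the marked points, and the orbits there are free because $R$ lies in the interior of the square. Over a point $(p,0)$ with $p\in R$, the toric moment map has a single $T$-orbit as its fiber, and this orbit corresponds to $(p,y_j)$.

If $p$ is in the interior of $R$, then $(p,0)$ lies only on the facet with normal $(0,0,1)$, and the orbit is free. If $p\in\partial R$, then $(p,0)$ also lies on a facet with normal $(\pm1,0,1)$ or $(0,\pm1,1)$. In this case the stabilizer contains one of the two circle factors of $T$.
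\end{proof}

In particular, the reduced spaces $p_2^{-1}(\varepsilon)/S^1$ and $p_2^{-1}(2-\varepsilon)/S^1$ of $X$ are both identified with the marked sphere $\Sigma$.

\subsection{Dehn twists induced by Hamiltonian diffeomorphisms}\label{sec:dehn}

\begin{proposition}\label{prop:dehn}
If $\varepsilon$ is sufficiently small, then for every $\beta\in\PMod_r$ there exists $\phi_\beta\in\Ham(X)$ such that
\begin{itemize}[leftmargin=*]
\item $\phi_\beta$ preserves $p_2$ and commutes with the circle action,
\item $\phi_\beta$ is the identity on $p_2^{-1}(2-\varepsilon)$, and
\item the map induced by $\phi_\beta$ on $p_2^{-1}(\varepsilon)/S^1=\Sigma$ represents $\beta$.
\end{itemize}
\end{proposition}

\begin{proof}
The mapping classes for which $\phi_\beta$ exists form a subgroup. The group $\PMod_r$ is generated by finitely many Dehn twists \cite[Chapter 4]{fm}. Hence it suffices to treat the Dehn twist about a single curve $\Gamma$, for all sufficiently small $\varepsilon$.

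The curve $\Gamma$ bounds a disc in $\Sigma$. We identify it symplectically with $\{z\in\C:\pi|z|^2\leq A\}$, where $A<1$. Choose $0<A'<A$ so that the marked points in this disc satisfy $\pi|z|^2<A'$. Let $w$ be the standard Darboux coordinate on $Q\smallsetminus\{p_2=2\}$, with $p_2=\pi|w|^2$, and set
$$\kappa=\pi|z|^2+\pi|w|^2.$$
Then $\{\kappa\leq A\}$ is a standard ball in $Q\times\Sigma$. The shell $\mathcal S=\{A'\leq\kappa\leq A\}$ contains none of the $2r$ points that are blown up. We take $\varepsilon$ so small that $\mathcal S$ is disjoint from the closures of the balls removed to form $X$, and that the annulus $\{A'-\varepsilon\leq\pi|z|^2\leq A\}$ contains no marked point. We also require $\varepsilon<A'$.

Let $\varrho$ be a smooth function that equals $1$ near $[0,A']$ and $0$ near $[A,\infty)$. For $\vartheta\in[0,\pi/2]$, consider the function
$$F_\vartheta=\varrho(\kappa)\,\pi|z\cos\vartheta+w\sin\vartheta|^2$$
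on $Q\times\Sigma$, extended by zero. It Poisson commutes with $\kappa$. On $\{\kappa\leq A'\}$ it generates a linear circle action of period one. Therefore its time-one map is supported in $\mathcal S$. This map defines a symplectomorphism $\phi^\vartheta$ of $X$, equal to the identity outside $\mathcal S$ and depending smoothly on $\vartheta$.

The function $F_{\pi/2}=\varrho(\kappa)p_2$ equals $p_2$ inside the shell and $0$ outside it. So it is also a smooth function on $X$. Since $p_2$ generates a circle action on $X$, the time-one map of $F_{\pi/2}$ on $X$ is $\phi^{\pi/2}$. It follows that $\phi^0$ is symplectically isotopic to the identity. As $X$ is simply connected, $\phi^0\in\Ham(X)$.

The function $F_0=\varrho(\kappa)\pi|z|^2$ Poisson commutes with $p_2$. Thus $\phi^0$ preserves $p_2$ and commutes with the circle action. It is the identity on $p_2^{-1}(2-\varepsilon)$, because $p_2\leq A<1$ on $\mathcal S$. On $p_2^{-1}(\varepsilon)/S^1$ it rotates the circle $\pi|z|^2=x$ by the angle
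$$2\pi\frac{d}{dx}\big(x\,\varrho(x+\varepsilon)\big).$$
This angle is $2\pi$ for $x\leq A'-\varepsilon$ and $0$ for $x\geq A-\varepsilon$. Hence the induced map is a Dehn twist about $\Gamma$ or its inverse.
\end{proof}

\subsection{Proof of Main Result \ref{mr2}}\label{sec:proof2}

We fix $\varepsilon$ as in Proposition \ref{prop:dehn} and use Definition \ref{def:twist} with $H=p_1$, $c_1=1$ and $c_2=\frac54$.

\subsubsection*{The tori}
Given $\beta\in\PMod_r$, let $L_t:X\to\R$ be a time-dependent Hamiltonian with time-one map $\phi_\beta$. Let $h$ be a smooth function that equals $0$ on $(-\infty,\frac34]$ and $1$ on $[1,\infty)$. By Lemma \ref{lem:Mr}(1), the function $h(p_1)L_t$ is defined on the slab, and it extends by zero to $\{p_1<\frac54\}$.

Its flow preserves $p_1$, and so it exists for all times. The time-one map $G_\beta$ equals $\mathrm{id}\times\phi_\beta$ on $\{1<p_1<\frac54\}$, where it commutes with $T$. Thus $G_\beta$ is a symplectic twist. By Lemma \ref{lem:twist}, it defines a Hamiltonian $T$-action on $M_r$, with a moment map $\Phi_\beta$. We let $T_\beta\subset\Ham(M_r)$ be its image.

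\subsubsection*{The monodromy}
Let $Y_\beta=\Phi_\beta^{-1}(\partial R)/T$, with its non-free orbits marked. Fix $c\in(1,\frac54)$. By Remark \ref{rmk:local} and Lemma \ref{lem:Mr}(2), the space $Y_\beta$ is obtained from
$$\big(\partial R\cap\{p_1\leq c\}\big)\times\Sigma\qquad\text{and}\qquad\big(\partial R\cap\{p_1\geq c\}\big)\times\Sigma$$
by gluing along the maps that $\phi_\beta$ induces over the two points $(c,\varepsilon)$ and $(c,2-\varepsilon)$. The first of these maps represents $\beta$ and the second is the identity. So $Y_\beta\to\partial R$ is a bundle of marked spheres. Its monodromy is $\beta$ or $\beta^{-1}$, depending on the orientation of $\partial R$.

\subsubsection*{Maximality}
Suppose that $T_\beta$ lies in a larger torus. This torus has dimension three, so its action is toric. Fix $p\in\partial R$. The toric moment map sends $\Phi_\beta^{-1}(p)$ onto a segment, and each of its fibers is a single orbit of the larger torus \cite{delzant}.

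The segment is not a point, since $\Phi_\beta^{-1}(p)/T$ is a two-sphere. Its interior lies in one open face of the moment polytope, so all points over the interior have the same stabilizer. There are only finitely many non-free $T_\beta$-orbits in $\Phi_\beta^{-1}(p)$, hence they all lie over the two endpoints. The fiber over an endpoint is connected and has constant stabilizer, so it contains at most one of them. This gives $r\leq2$, a contradiction.

\subsubsection*{Conjugate tori}
Let $\Psi$ be a symplectomorphism that conjugates $T_\beta$ to $T_{\beta'}$. Then
$$\Phi_{\beta'}\circ\Psi=I\circ\Phi_\beta$$
for an affine automorphism $I$ of $\R^2$, and $\Psi$ sends orbits to orbits and non-free orbits to non-free orbits.

By Remark \ref{rmk:local}, both moment images equal $[0,2]^2$, and the image $\mathcal N$ of the non-free orbits is the same for both actions. Hence $I$ preserves the square, its center and $\mathcal N$. By Lemma \ref{lem:Mr}(2), the interior of $R$ is the component of $\R^2\smallsetminus\mathcal N$ that contains the center. Thus $I(\partial R)=\partial R$.

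It follows that $\Psi$ induces a homeomorphism $Y_\beta\to Y_{\beta'}$ that preserves the marked points and covers a homeomorphism of the circle $\partial R$. Its restriction to a fiber conjugates $\beta$ to $\beta'$ or to $\beta'^{-1}$ in $\mathrm{Mod}^\pm_r$. \qed

\begin{proof}[Proof of the Corollary]
For $d\leq2$ there are finitely many conjugacy classes: this is classical for the sphere, and it is Pinsonnault's theorem \cite{pinsonnault} in dimension four. For $d\geq4$, apply Main Result \ref{mr1} to $(S^2)^d$.

For $d=3$, take $r=4$ and let $\beta$ be the Dehn twist about a curve with two marked points on each side. Every conjugate of $\beta^k$ in $\mathrm{Mod}_4^\pm$ is the $(\pm k)$-th power of a Dehn twist about an essential curve. Two non-trivial powers of such twists coincide only if their exponents do \cite[Section 3.3]{fm}. By Main Result \ref{mr2}, the tori $T_{\beta^k}$, $k\geq1$, are pairwise non-conjugate.
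\end{proof}

\section{Final remarks}\label{sec:final}

\subsection{Equivariant cohomology does not separate the actions}
Let $N$ be a point in Section \ref{sec:products}. The formula that defines $\rho'_k$ also makes $B\times\C^2$ a $T$-equivariant vector bundle, whose projectivization is $(M,\rho'_k)$. Its fiber at every fixed point of $B$ is isomorphic to the sum of $\chi$ and the trivial representation. Since $H^*_T(B)$ injects into the equivariant cohomology of the fixed point set, the equivariant Chern classes of this bundle do not depend on $k$. By the projective bundle formula, neither does the algebra $H_T^*(M)$.

Moreover, each $\rho_k(T)$ with $k\geq1$ is itself a maximal torus. Otherwise it would lie in a toric action, which preserves a K\"ahler structure \cite{delzant}, contradicting Proposition \ref{prop:kahler}.

\subsection{Limits of the method}
Both constructions need a sphere that is small compared with the rest of the manifold, and we have not estimated $\varepsilon_0$. They do not decide whether finiteness holds for $\C P^d$, or for products of spheres of equal area. The manifolds $M_r$ come with no toric action, so we also leave open whether a toric manifold of dimension six can have infinitely many conjugacy classes of maximal tori. Finally, we do not address whether Pinsonnault's theorem extends to the four dimensional orbifolds of \cite{gms}.

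\end{document}
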